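\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title[Burr's conjecture for paths and trees]{Burr's Oriented Tree Conjecture Holds up to a Factor $3/2$ for Paths and $O(\sqrt{\log k})$ in General}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an oriented tree $T$ let
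\[
        b(T)=\min\{b:\text{ every digraph $D$ with $\chi(D)\ge b$ contains $T$}\}.
\]
Burr conjectured in 1980 that $b(T)\le 2k-2$ whenever $T$ has $k\ge2$ vertices. The best previous bound, even for oriented paths, had order $k^{3/2}$. We settle the problem of finding a linear bound for paths, by proving that
\[
        b(P)\le 3k-4
\]
for every oriented path $P$ on $k$ vertices. For arbitrary oriented trees we prove
\[
        b(T)=O\bigl(k\sqrt{\log k}\bigr),
\]
which determines the exponent in Burr's problem. If the directed paths in $T$ have length $o(k/\log^2k)$, as they do in almost every orientation of any tree, then $b(T)\le(4+o(1))k$.

The bounds for trees come from a peeling and random-thinning argument, which shows that a digraph of maximum out-degree $k$ has a dominating set of chromatic number $O(\log k)$. The bound for paths embeds one block at a time and allows the starting position to vary by one step.
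\end{abstract}

\maketitle

\section{Introduction}

Burr \cite{Burr} conjectured that every digraph of chromatic number at least $2k-2$ contains every oriented tree on $k\ge2$ vertices. The number $2k-2$ cannot be lowered, since a regular tournament on $2k-3$ vertices has no out-star on $k$ vertices. For tournaments the statement is Sumner's conjecture, proved for large $k$ by K\"uhn, Mycroft and Osthus \cite{KMO}. For general digraphs Burr obtained the bound $(k-1)^2$. Addario-Berry, Havet, Linhares Sales, Reed and Thomass\'e \cite{AHLRT} reduced it to $k^2/2-k/2+1$, and Bessy, Gon\c{c}alves and Reinald \cite{BGR} to $O(k^{3/2})$. Naia \cite{Naia} proved a bound $O(k\log n)$, which depends on the order $n$ of the host. The conjecture was recently settled for antidirected trees; see \cite[Corollary 6.2]{SSW}.

For an oriented tree $T$, define
\[
        b(T)=\min\{b:\text{ every digraph $D$ with $\chi(D)\ge b$ contains $T$}\}.
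\]
Oriented paths have a history of their own, surveyed by Stein \cite{Stein}. A \emph{block} of an oriented path is a maximal directed subpath. A $k$-vertex path with one block has $b(P)=k$ by the Gallai--Roy theorem \cite{Gallai,Roy}. Addario-Berry, Havet and Thomass\'e \cite{AHT} proved the same for two blocks and $k\ge4$. For $t\ge2$ blocks, Bessy, Gon\c{c}alves and Reinald \cite{BGR} obtained $(t-1)(k-3)+3$. To our knowledge, no bound of smaller order than $k^{3/2}$ was known for all oriented paths.

\subsection{Main theorems}

Our first result gives a linear bound for paths, whatever the number of blocks.

\begin{theorem}[Oriented paths]\label{thm:paths}
Let $k\ge2$. Every digraph of chromatic number at least $3k-4$ contains every oriented path on $k$ vertices.
\end{theorem}

Our second result shows that the threshold for all trees is $k^{1+o(1)}$.

\begin{theorem}[Oriented trees]\label{thm:trees}
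There is an absolute constant $C$ such that every oriented tree $T$ on $k\ge2$ vertices satisfies
\[
        b(T)\le Ck\sqrt{\log k}.
\]
\end{theorem}

Neither theorem reaches the value $2k-2$. Burr's conjecture in its exact form remains open, and so does a linear bound valid for every tree. The only trees for which we fail to obtain a linear bound are those containing very long directed paths.

\begin{theorem}[Trees without long directed paths]\label{thm:short}
Let $0<\eps\le1/2$. If $T$ is an oriented tree on $k\ge2$ vertices in which every directed path has length at most $h$, then
\[
        b(T)\le(4+156\eps)k+1200\,\eps^{-3}h\log^2k.
\]
In particular, $b(T)\le(4+o(1))k$ whenever $h=o(k/\log^2k)$.
\end{theorem}

\begin{corollary}[Almost all orientations]\label{cor:random}
Let $T$ be a uniformly random orientation of any tree on $k$ vertices. With probability at least $1-1/k$ we have $b(T)\le(4+o(1))k$, where the $o(1)$ term depends only on $k$.
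\end{corollary}

\subsection{Sparse domination}

The results on trees rest on the following statement, in which no bound depends on the size of the digraph.

\begin{theorem}[Sparse domination]\label{thm:dom}
Let $k\ge2$ and $s\ge1$ be integers, and let $0<\eps\le1/2$. Every digraph $D$ has a vertex set $X$ with
\[
        \chi(D[X])\le(4+16\eps)s+140\,\eps^{-2}\log k
\]
such that every vertex outside $X$ has at least $s$ out-neighbours in $X$ or at least $k$ out-neighbours in $D$.
\end{theorem}

With $s=1$ this lets us add a leaf to a tree at a cost of $O(\log k)$ colours, which already gives $b(T)=O(k\log k)$.

The plan of the proof resembles that of Li's work \cite{Li} on high-girth subgraphs of polynomially sparse graphs. Li peels off vertices of high degree until the degrees are bounded by a suitable power of the chromatic number, and only then thins at random. We make two similar moves. Here polynomial sparsity need not be assumed. Vertices of out-degree at least $k$ need no help, and the others can be peeled into layers of degree $O(k^2)$. Weights defined by a linear system have been used before to control in-degrees in majority colouring \cite{GKP,KS}. Rounding a fixed point at random is familiar from the theory of Lipschitz games \cite{AzS}.

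Theorem \ref{thm:dom} is proved in Sections \ref{sec:peel} and \ref{sec:thin}. Section \ref{sec:paths}, which is independent of them, proves Theorem \ref{thm:paths}. Sections \ref{sec:ext} and \ref{sec:boot} combine the two arguments.

\subsection{Conventions and notation}

Digraphs are finite and have no loops or repeated arcs; directed $2$-cycles are allowed. Adjacency and chromatic number refer to the underlying graph. We abbreviate $\chi(D[X])$ to $\chi(X)$, with $\chi(\emptyset)=0$. Copies of a tree need not be induced. The length of a path is its number of arcs, $|T|$ is the number of vertices of $T$, and $\log$ is the natural logarithm. A leaf is an \emph{out-leaf} if it is the head of its arc, and an \emph{in-leaf} otherwise. Reversing every arc of $T$ does not change $b(T)$.

If $D$ has maximum out-degree at most $d$, then each non-empty subgraph has a vertex of degree at most $2d$, so
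\begin{equation}\label{eq:deg}
        \chi(D)\le2d+1.
\end{equation}
We use two classical theorems on digraphs.
\begin{itemize}
\item \emph{Gallai--Roy} \cite{Gallai,Roy}: a digraph with no directed path of length $\ell$ has chromatic number at most $\ell$.
\item \emph{Bondy} \cite{Bondy}: a strongly connected digraph $D$ with at least two vertices has a directed cycle of length at least $\chi(D)$.
\end{itemize}
We also use Brouwer's fixed-point theorem and two probabilistic tools \cite{AS,JLR}.
\begin{itemize}
\item \emph{Chernoff}: let $S$ be a sum of independent Bernoulli variables with mean $\mu$, and let $0<\eps<1$. If $\mu\ge t$, then $\Prob(S<(1-\eps)t)\le e^{-\eps^2t/2}$. If $\mu\le t$, then $\Prob(S>(1+\eps)t)\le e^{-\eps^2t/3}$.
\item \emph{Local lemma}: suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but at most $d$ of the others. If $eq(d+1)\le1$, then with positive probability none of them occurs.
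\end{itemize}

\section{Peeling by scale}\label{sec:peel}

A digraph of bounded out-degree may have arbitrarily large in-degrees, so the local lemma cannot be applied to it directly. We sort the vertices by a weight that measures in-degree recursively.

\begin{lemma}[Scale decomposition]\label{lem:scale}
Let $D$ have maximum out-degree at most $k$, where $k\ge1$. There is a map $\beta:V(D)\to\mathbb Z_{\ge0}$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\beta(v)\ge\beta(u)-1$ for every arc $u\to v$;
\item every vertex $v$ has fewer than $4k^2$ in-neighbours $u$ with $\beta(u)=\beta(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_j(v)$ count the directed walks of length $j$ ending at $v$, and set
\[
        \pi(v)=\sum_{j\ge0}\frac{w_j(v)}{(2k)^j}.
\]
The series converges because $w_j(v)\le|V(D)|k^j$. Splitting a walk at its last arc gives
\begin{equation}\label{eq:pi}
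        \pi(v)=1+\frac1{2k}\sum_{u\to v}\pi(u).
\end{equation}
Define $\beta(v)=\lfloor\log_{2k}\pi(v)\rfloor$. If $u\to v$, then \eqref{eq:pi} gives $\pi(v)>\pi(u)/(2k)$, which proves (i). If $\beta(u)=\beta(v)$, then $\pi(u)>\pi(v)/(2k)$. So if $v$ has $r$ such in-neighbours, \eqref{eq:pi} gives $\pi(v)>r\pi(v)/(4k^2)$. This proves (ii).
\end{proof}

\section{Random thinning}\label{sec:thin}

We now choose the dominating set one scale at a time, starting with the heaviest. The sampling probabilities are given by a fixed point.

\begin{proof}[Proof of Theorem \ref{thm:dom}]
Vertices of out-degree at least $k$ satisfy the conclusion automatically, so we delete them. It then suffices to treat a digraph $D$ of maximum out-degree at most $k$, and to find a set $X$ of the stated chromatic number in which every vertex outside $X$ has at least $s$ out-neighbours. Put
\[
        \Lambda=\log(8ek^3),\qquad t=\frac{s}{1-\eps}+\frac{3\Lambda}{\eps^2}.
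\]
Take $\beta$ from Lemma \ref{lem:scale}, and split $V(D)$ into two classes according to the parity of $\beta$. For each class $U$ we shall find $X_U\subseteq U$ such that
\begin{equation}\label{eq:goal}
\begin{aligned}
        |N^+(v)\cap X_U|&\ge(1-\eps)t &&\text{for }v\in U\setminus X_U,\\
        |N^+(v)\cap X_U|&\le(1+\eps)t &&\text{for }v\in X_U.
\end{aligned}
\end{equation}

By Lemma \ref{lem:scale}(i), $\beta$ does not decrease along any arc of $D[U]$. We process the level sets of $\beta$ in $U$ in decreasing order of $\beta$. Let $B$ be the current level set, and let $X'$ be the part of $X_U$ already chosen. For $v\in B$, all out-neighbours of $v$ in $U$ lie in $B$ or in sets already processed. Later choices therefore cannot affect \eqref{eq:goal} at $v$.

For $p\in[0,1]^B$ and $v\in B$, write
\[
        L_v(p)=|N^+(v)\cap X'|+\sum_{u\in N^+(v)\cap B}p_u.
\]
The map
\[
        p\longmapsto\Bigl(\min\bigl\{1,\max\{0,\,p_v+t-L_v(p)\}\bigr\}\Bigr)_{v\in B}
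\]
is a continuous self-map of $[0,1]^B$. Let $p$ be a fixed point. Then
\begin{equation}\label{eq:fixed}
        p_v<1\ \Longrightarrow\ L_v(p)\ge t,
        \qquad
        p_v>0\ \Longrightarrow\ L_v(p)\le t.
\end{equation}

Form $Y\subseteq B$ by including each $v$ independently with probability $p_v$. The variable
\[
        S_v=|N^+(v)\cap(X'\cup Y)|
\]
is a sum of independent Bernoulli variables, some of them constant, and has mean $L_v(p)$. Let $E_v$ be the event that either $p_v<1$ and $S_v<(1-\eps)t$, or $p_v>0$ and $S_v>(1+\eps)t$. By \eqref{eq:fixed} and Chernoff's bounds,
\[
        \Prob(E_v)\le2e^{-\eps^2t/3}\le2e^{-\Lambda}=\frac1{4ek^3}.
\]
The event $E_v$ is determined by the choices at the at most $k$ vertices of $N^+(v)\cap B$. Each of these has fewer than $4k^2$ in-neighbours in $B$, by Lemma \ref{lem:scale}(ii). Thus $E_v$ is mutually independent of all but at most $4k^3-1$ of the other events.

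By the local lemma, some outcome $Y$ avoids every $E_v$. We add $Y$ to $X'$. Vertices of $B\setminus Y$ have $p_v<1$ and vertices of $Y$ have $p_v>0$, so \eqref{eq:goal} holds throughout $B$. This completes the construction of $X_U$.

Let $X$ be the union of the two sets $X_U$. Every vertex outside $X$ has at least $(1-\eps)t\ge s$ out-neighbours in $X$. For $\eps\le1/2$ and $k\ge2$ we have $(1+\eps)/(1-\eps)\le1+4\eps$ and $\Lambda\le7.5\log k$. Hence \eqref{eq:deg} gives
\[
        \chi(X)\le4(1+\eps)t+2
        \le(4+16\eps)s+\frac{18\Lambda}{\eps^2}+2
        \le(4+16\eps)s+\frac{140\log k}{\eps^2}.\qedhere
\]
\end{proof}

For later use, note that when $s=1$ and $\eps=1/2$ the bound is
\begin{equation}\label{eq:single}
        12+560\log k\le600\log k.
\end{equation}

\section{Oriented paths}\label{sec:paths}

The logarithm in Theorem \ref{thm:dom} is the price of prescribing the direction of the arc that joins a vertex to the dominating set. It disappears if either direction is accepted. The next lemma separates long cycles from a remainder that is coloured by Bondy's theorem. That theorem was also used for paths with two blocks in \cite{AHT}.

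Given a partition $V(D)=W_1\cup W_2$, with empty parts allowed, call a path or cycle \emph{pure} if it lies inside one part.

\begin{lemma}[Anchors]\label{lem:anchor}
Let $\ell\ge1$, and let $V(D)=W_1\cup W_2$ be a partition. There is a set $Z\subseteq V(D)$ with $\chi(Z)\le3\ell$ such that every vertex outside $Z$ is adjacent to the first vertex of a pure directed path of length $\ell$ in $D[Z]$.
\end{lemma}

\begin{proof}
Call $x$ an \emph{anchor} of a set $S$ if $x$ is the first vertex of a pure directed path of length $\ell$ in $D[S]$. An anchor of $S$ is an anchor of every superset of $S$.

\smallskip
\noindent\emph{Long cycles.}
Start with $R=V(D)$. While $D[R]$ has a pure directed cycle of length greater than $\ell$, select a shortest such cycle $C$, and delete from $R$ the vertices of $C$ and all their neighbours. Let $Q$ be the set of vertices on the selected cycles. From now on $R$ denotes the final remainder.

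Every vertex of $Q$ is an anchor of $Q$, so every vertex outside $Q\cup R$ is adjacent to an anchor of $Q$. No arc joins two different selected cycles, and no arc joins $Q$ and $R$.

Let $C=c_0c_1\dots c_{n-1}$ be a selected cycle, with indices modulo $n$. Any arc of $D[V(C)]$ not on $C$ has the form $c_i\to c_{i-j}$ with $1\le j\le n-2$. It closes a pure directed cycle of length $j+1<n$, so $j\le\ell-1$ by the choice of $C$. Hence $D[Q]$ has maximum out-degree at most $\ell$, and \eqref{eq:deg} gives
\[
        \chi(Q)\le2\ell+1\le3\ell.
\]

\smallskip
\noindent\emph{The remainder.}
List the strong components of $D[R\cap W_1]$ and of $D[R\cap W_2]$ as $K_1,\dots,K_r$, in an order in which no arc inside $W_1$ or inside $W_2$ goes from an earlier component to a later one. There is no pure directed cycle of length greater than $\ell$ in $D[R]$. By Bondy's theorem, $\chi(K_i)\le\ell$ for every $i$.

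Set $S_0=\emptyset$ and
\[
        S_i=S_{i-1}\cup\{v\in K_i:\ v\text{ is adjacent to no anchor of }S_{i-1}\},
\]
and let $S=S_r$. By construction, every vertex of $R\setminus S$ is adjacent to an anchor of $S$.

A pure directed path in $D[R]$ that starts in $K_i$ stays in $K_1\cup\dots\cup K_i$. So an anchor of $S$ lying in $K_i$ is already an anchor of $S_i$, and it has no neighbour in $S\cap K_j$ for any $j>i$. Anchors in different components are therefore non-adjacent, and the set of all anchors of $S$ is $\ell$-colourable.

The non-anchors in $S\cap W_1$ span no directed path of length $\ell$, so they are $\ell$-colourable by the Gallai--Roy theorem. The same holds in $S\cap W_2$. Thus $\chi(S)\le3\ell$. Since no arc joins $Q$ and $S$, the set $Z=Q\cup S$ has the required properties.
\end{proof}

Let $P=p_0p_1\dots p_n$ be an oriented path, and let $Z\subseteq V(D)$. A vertex $v\notin Z$ is \emph{$i$-ready over $Z$} if $D$ contains a copy of $p_ip_{i+1}\dots p_n$ in which $p_i$ is mapped to $v$ and all other vertices are mapped into $Z$.

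Where two blocks meet, an arc between $v$ and an anchor is useful in either direction. It can serve as the first arc of the later block or as the last arc of the earlier one. This leaves two possible positions for $v$. The next proposition shows that the number of possibilities never grows beyond two.

\begin{proposition}[Two consecutive positions]\label{prop:ready}
Let $P=p_0\dots p_n$ be an oriented path whose first block is $p_0\dots p_a$, where $1\le a\le n$. Every digraph $D$ has a vertex set $Z$ with
\[
        \chi(Z)\le3(n-a)
\]
such that every vertex outside $Z$ is $a$-ready or $(a-1)$-ready over $Z$.
\end{proposition}

\begin{proof}
Let $0=a_0<a_1<\dots<a_m=n$ be the indices of the ends of the blocks, so that $a_1=a$. For $j=m,m-1,\dots,1$ we construct a set $Z_j$ with $\chi(Z_j)\le3(n-a_j)$ such that every vertex outside $Z_j$ is $a_j$-ready or $(a_j-1)$-ready over $Z_j$. We may take $Z_m=\emptyset$.

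Suppose that $Z_j$ is given and $j\ge2$. Put $c=a_{j-1}$ and $\ell=a_j-c$. After reversing all arcs of both $D$ and $P$ if necessary, we have
\[
        p_{c-1}\leftarrow p_c\to p_{c+1}\to\dots\to p_{c+\ell}.
\]
Let $W_2$ be the set of $(a_j-1)$-ready vertices over $Z_j$, and let $W_1=V(D)\setminus(Z_j\cup W_2)$. All vertices of $W_1$ are $a_j$-ready.

If $\ell\ge2$, apply Lemma \ref{lem:anchor} to $D[W_1\cup W_2]$ with this partition. If $\ell=1$, the vertices of $W_2$ are already $c$-ready, and we apply the lemma to $D[W_1]$ with an empty second part. In either case let $Z'$ be the resulting set, and put $Z_{j-1}=Z_j\cup Z'$. Then
\[
        \chi(Z_{j-1})\le3(n-a_j)+3\ell=3(n-c).
\]

Let $v\notin Z'$ be a vertex of the digraph to which the lemma was applied. There is a pure directed path $x_0\to x_1\to\dots\to x_\ell$ in $D[Z']$ with $x_0$ adjacent to $v$. Put $d=\ell$ if this path lies in $W_1$, and $d=\ell-1$ if it lies in $W_2$. The latter happens only when $\ell\ge2$, so $1\le d\le\ell$. Every $x_i$ is $(c+d)$-ready over $Z_j$.
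\begin{itemize}
\item If $x_0\to v$, map $p_{c-1},p_c,\dots,p_{c+d}$ to $v,x_0,\dots,x_d$.
\item If $v\to x_0$, map $p_c,p_{c+1},\dots,p_{c+d}$ to $v,x_0,\dots,x_{d-1}$.
\end{itemize}
In both cases the image of $p_{c+d}$ is $(c+d)$-ready over $Z_j$, and no vertex of $Z_j$ has been used. The copy can therefore be completed inside $Z_j$. So $v$ is $(c-1)$-ready or $c$-ready over $Z_{j-1}$, as required. Finally take $Z=Z_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
Let $P=p_0\dots p_n$ with $n=k-1$, and suppose that $D$ contains no copy of $P$. Take $a$ and $Z$ from Proposition \ref{prop:ready}. Split $V(D)\setminus Z$ into a set $W_1$ of $a$-ready vertices and a set $W_2$ of $(a-1)$-ready vertices.

A directed path of length $a$ in $W_1$, read from the appropriate end, is a copy of $p_0\dots p_a$. It would extend through $Z$ to a copy of $P$. Hence $\chi(W_1)\le a$ by the Gallai--Roy theorem. In the same way $\chi(W_2)\le a-1$; for $a=1$ this says that $W_2$ is empty. Therefore
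\[
        \chi(D)\le3(n-a)+2a-1=3k-4-a\le3k-5.\qedhere
\]
\end{proof}

\section{Three extension lemmas}\label{sec:ext}

Throughout this section $k\ge2$, and $T$ is an oriented tree with at most $k$ vertices. Each lemma compares $b(T)$ with $b(T')$ for a subtree $T'$. In each proof we delete a set of small chromatic number from the host, and show that any copy of $T'$ in the rest extends to a copy of $T$.

\begin{lemma}[Leaves]\label{lem:leaves}
Let $T'$ be obtained from $T$ by deleting $s\ge1$ leaves, either all out-leaves or all in-leaves. For $0<\eps\le1/2$,
\[
        b(T)\le b(T')+(4+16\eps)s+140\,\eps^{-2}\log k.
\]
\end{lemma}

\begin{proof}
By symmetry, assume that the deleted vertices are out-leaves. Let $\chi(D)$ be at least the right-hand side, and take $X$ from Theorem \ref{thm:dom}. Then $D-X$ contains a copy of $T'$. Add the missing leaves one at a time. Before each addition, fewer than $k$ vertices are in use, and fewer than $s$ of them lie in $X$. The image of the neighbour of the next leaf lies outside $X$, so it has an unused out-neighbour.
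\end{proof}

A path $p_0\dots p_n$ in $T$ is \emph{pendant} if $p_n$ is a leaf and $p_1,\dots,p_{n-1}$ have degree two in $T$. One further application of Theorem \ref{thm:dom} merges the two positions in Proposition \ref{prop:ready}.

\begin{lemma}[Tails]\label{lem:tail}
Let $P=p_0\dots p_n$ be a pendant path of $T$ with first block $p_0\dots p_a$, and let $T'=T-\{p_a,\dots,p_n\}$. Then
\[
        b(T)\le b(T')+3(n-a)+600\log k.
\]
\end{lemma}

\begin{proof}
Assume that $p_{a-1}\to p_a$, and let $\chi(D)$ be at least the right-hand side. Take $Z$ from Proposition \ref{prop:ready}. Split the other vertices into a set $W_1$ of $a$-ready vertices and a set $W_2$ of $(a-1)$-ready vertices. Apply Theorem \ref{thm:dom} to $D[W_1]$ with $s=1$ and $\eps=1/2$, obtaining $X\subseteq W_1$. By \eqref{eq:single}, there is a copy of $T'$ in $D-(Z\cup X)$.

Let $v$ be the image of $p_{a-1}$. If $v\in W_2$, complete the copy inside $Z$. Otherwise $v\in W_1\setminus X$, so $v$ has an out-neighbour in $X$ or at least $k$ out-neighbours in $W_1$. In either case it has an unused out-neighbour $u\in W_1$. Map $p_a$ to $u$ and complete the copy inside $Z$.
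\end{proof}

The last lemma is not new. It is the gluing argument for directed paths of Bessy, Gon\c{c}alves and Reinald \cite{BGR}, which uses the bound for acyclic digraphs from \cite{AHLRT}. We give both short proofs.

\begin{lemma}[Directed pendant paths]\label{lem:directed}
Let $p_0\dots p_\ell$ be a pendant path of $T$ with a single block, where $\ell\ge1$, and let $T'=T-\{p_1,\dots,p_\ell\}$. Then
\[
        b(T)\le b(T')+k+\ell-2.
\]
\end{lemma}

\begin{proof}
An acyclic digraph has an independent set in which every other vertex has an out-neighbour: choose it greedily, starting from the sinks. The same holds with in-neighbours. Deleting such a set for each successive leaf shows, by induction on $|T|$, that an acyclic digraph of chromatic number at least $|T|$ contains $T$.

Assume that the path is directed away from $p_0$. Suppose that $\chi(D)\ge b(T')+k+\ell-2$ and that $D$ has no copy of $T$. Let $V_0=V(D)$, and let $X_0$ be a maximal acyclic subset of $V_0$. Given $V_i$ and $X_i$, let $Y_i$ be the set of sinks of $D[X_i]$ and put $V_{i+1}=V_i\setminus Y_i$. Extend $X_i\setminus Y_i$ to a maximal acyclic subset $X_{i+1}$ of $V_{i+1}$.

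Every vertex of $V_{i+1}$ has an out-neighbour in $X_i$, since it is either a non-sink of $D[X_i]$ or closes a directed cycle with $X_i$. For a vertex of $Y_{i+1}$ this out-neighbour is not in $X_{i+1}$, so it lies in $Y_i$.

Let $Z=Y_0\cup\dots\cup Y_{\ell-2}\cup X_{\ell-1}$. The sets $Y_i$ are independent and $\chi(X_{\ell-1})\le k-1$, so $\chi(Z)\le k+\ell-2$. Hence $D-Z$ contains $T'$. From the image of $p_0$, step into $X_{\ell-1}$, follow arcs of $D[X_{\ell-1}]$ to a vertex of $Y_{\ell-1}$, and continue through $Y_{\ell-2},\dots,Y_0$. This directed path has length at least $\ell$, and all its vertices after the first lie in $Z$. It completes a copy of $T$, a contradiction.
\end{proof}

\section{Bootstrapping to all oriented trees}\label{sec:boot}

Lemma \ref{lem:leaves} is efficient when there are many leaves, and the other two lemmas are efficient when there are few.

\begin{proposition}[Few leaves]\label{prop:few}
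Let $k\ge2$. Let $T$ be an oriented tree with at most $k$ vertices and at most $\lambda$ leaves, in which every directed path has length at most $h$. Then
\[
        b(T)\le3|T|+\lambda\min\{k+600\log k,\ 600h\log k\}.
\]
\end{proposition}

\begin{proof}
Write $M$ for the minimum. The tree can be built from a single vertex by attaching at most $\lambda$ pendant paths in turn. It is enough to show that attaching a path of length $n$ increases $b$ by at most $3n+M$.

Let $a\le h$ be the length of the first block of this path. By Lemma \ref{lem:tail}, its last $n-a+1$ vertices cost at most $3(n-a)+600\log k$. If $a\ge2$, a directed pendant path of length $a-1$ remains. It costs at most $k+a$ by Lemma \ref{lem:directed}. It also costs at most $600(a-1)\log k$, by \eqref{eq:single} and $a-1$ applications of Lemma \ref{lem:leaves}. The better of the two totals is at most $3n+M$.
\end{proof}

\begin{proposition}[Leaf stripping]\label{prop:strip}
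Let $T$ be an oriented tree on $k\ge2$ vertices in which every directed path has length at most $h$. For every $\sigma>0$ and $0<\eps\le1/2$,
\[
        b(T)\le\left(4+16\eps+\frac{140\log k}{\eps^2\sigma}\right)k
        +2\sigma\min\{k+600\log k,\ 600h\log k\}.
\]
\end{proposition}

\begin{proof}
Let $A$ denote the expression in parentheses. While the current tree has at least $\sigma$ leaves of one of the two types, delete all leaves of that type. By Lemma \ref{lem:leaves}, a step that deletes $s\ge\sigma$ leaves costs at most $As$. The process ends with a subtree $T'$ that has fewer than $2\sigma$ leaves, and
\[
        b(T)\le b(T')+A(k-|T'|).
\]
Apply Proposition \ref{prop:few} to $T'$ and use $A\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Proposition \ref{prop:strip} with $\eps=1/2$ and $\sigma=\sqrt{\log k}$ gives
\[
        b(T)\le\bigl(12+560\sqrt{\log k}\bigr)k+2\sqrt{\log k}\,(k+600\log k)
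        =O\bigl(k\sqrt{\log k}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Apply Proposition \ref{prop:strip} with $\sigma=\eps^{-3}\log k$, using the second term of the minimum. If $h=o(k/\log^2k)$, take $\eps=(h\log^2k/k)^{1/4}$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
An ordered pair of vertices at distance $r$ is joined by a directed path with probability $2^{-r}$. There are fewer than $k^2$ ordered pairs. So with probability at least $1-1/k$, every directed path has length less than $3\log_2k$, and Theorem \ref{thm:short} applies.
\end{proof}

\section{Limits of the method}\label{sec:limits}

\begin{remark}[Sharpness of sparse domination]
Both terms in Theorem \ref{thm:dom} are needed. In a tournament, $\chi(X)=|X|$ for every set $X$. For $s\le k$, a regular tournament on $2s-1$ vertices forces $\chi(X)=2s-1$. Erd\H{o}s \cite{Erdos} showed that some tournaments on $k$ vertices have no dominating set of size less than $(1-o(1))\log_2k$, so the logarithm is necessary even for $s=1$. The same tournaments show that Lemma \ref{lem:anchor} fails if the anchor is required to be an out-neighbour.
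\end{remark}

The factor $\sqrt{\log k}$ in Theorem \ref{thm:trees} has a single cause. The first block of a pendant path has no earlier block that could absorb an arc of the wrong direction. For that block we must pay either $O(\log k)$ colours per vertex or the additive $k$ in Lemma \ref{lem:directed}.

\begin{question}[Cheap directed pendant paths]\label{q:main}
Can the term $k+\ell-2$ in Lemma \ref{lem:directed} be replaced by $O(\ell+k/\log k)$?
\end{question}

If so, the proofs of Propositions \ref{prop:few} and \ref{prop:strip}, with $\sigma=\log k$, would give $b(T)=O(k)$ for every oriented tree on $k$ vertices.

\end{document}
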